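\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[utf8]{inputenc}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\DeclareMathOperator{\aut}{aut}
\def\Fb{\mathbf{F}}
\def\Pb{\mathbf{P}}
\def\Zb{\mathbf{Z}}
\def\DD{\mathcal{D}}
\def\mm{\mathfrak{m}}

\begin{document}
\baselineskip 16pt

\begin{center}
{\Large\bf Genus zero Hurwitz numbers\\[4pt] and lifts of the Frobenius map}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\begin{abstract}
The Hurwitz existence problem asks which ramification profiles allowed by the
Riemann--Hurwitz formula actually occur. A general sufficient condition, valid in
arbitrary degree, is proved for rational functions. For every $B$ there is a $c$
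such that profiles with parts at most $B$ always occur, provided all but at most
one of them have, for each $e\ge 2$, at least $c$ parts not divisible by $e$.
A similar result holds when the mean part is bounded and all parts are small
compared with the degree. In this range, Zieve's conjecture is thus true up to a
bounded number of parts. The degree is written as a sum of three or four primes,
the Frobenius map is lifted to characteristic zero at each of them, and the lifts
are joined by a $p$-adic gluing theorem. In prime degree the lifts are counted
exactly, which shows that the Goulden--Jackson formula for polynomials is a lower
bound for every genus zero Hurwitz number.
\end{abstract}

\tableofcontents

\section{Introduction: the Hurwitz existence problem}

Weighted Hurwitz numbers \cite{GH}, including the quantum ones built from the
Macdonald kernel in \cite{H}, are linear combinations of pure Hurwitz numbers. The
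latter count branched coverings of the sphere with prescribed ramification profiles
$\mu^{(1)},\dots,\mu^{(k)}$. The generating $\tau$-functions \cite{Ok,GH,H} retain
two of the profiles and record only the lengths of the others. When three or more
profiles are specified, it is not even known which pure Hurwitz numbers are nonzero.
This is the existence problem of Hurwitz \cite{Hu}. Over a base of positive genus
the Riemann--Hurwitz formula is the only obstruction \cite{EKS}. Over the sphere it
is not, and most of the known exceptions arise when the covering surface is also a
sphere; see the survey \cite{Pe}. This case, that of rational functions, is the
subject of the present paper.

The answer is known when one profile has a single part \cite{Th,EKS} or two parts
\cite{Pa,BP}, and when all profiles but two have a single nontrivial part
\cite{Bo,Za,SX}. In general it can depend on the arithmetic of the degree \cite{PP}.
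Two conjectures describe what is expected. The prime degree conjecture \cite{EKS}
says that there are no exceptions when the degree is prime. Zieve's conjecture
(see \cite{Pe}) concerns all degrees. It says that there are no exceptions when the
parts of each profile have greatest common divisor $1$, apart from the Euclidean
cases $\sum_i(1-1/\mathrm{lcm}\,\mu^{(i)})=2$.

The main results below, Theorems \ref{bounded} and \ref{mean}, prove a form of
Zieve's conjecture in which the coprimality is required to survive the deletion of
a bounded number of parts. They apply to any degree and any number of branch
points, and allow every profile to have a number of parts proportional to the
degree. For bounded ramification indices, one profile needs no coprimality at all.
This covers planar maps with prescribed vertex and face degrees. Zieve's conjecture
itself is not proved: the number of deleted parts depends on a bound for the
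ramification, and is not made explicit.

There are two ingredients. Theorem \ref{prime} is a sharp lower bound for Hurwitz
numbers of prime degree $p$, obtained by counting rational functions congruent to
$x^p$ modulo $p$. Theorem \ref{gluing} passes from degree $s<p$ to degree $s+p$.
Unlike the usual cut-and-paste operations, it needs no information about which
vertices and faces of the smaller covering are adjacent. It can therefore be
iterated, and combined with Vinogradov's three primes theorem. Section
\ref{examples} contains applications, among them an inequality for weighted Hurwitz
numbers, and describes the limits of the results.

Coverings whose reduction consists of an inseparable component with separable tails
were analysed by Raynaud \cite{Ra} and Wewers \cite{We}, who proved a lifting
theorem for three-point Galois covers. Polynomials of prime degree were studied in
this way by Zapponi \cite{Zap}. The geometry behind Theorem \ref{gluing} is the one
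found in these works, although the proof given here is direct. Lemma \ref{tail}(ii)
is due to Henrio \cite{He}. I also recall an announcement, I believe by Song, Wen
and Zhang, of a proof of the prime degree conjecture based on \cite{He,We}. I have
not been able to consult it, and claim no priority for the bare existence statement
in prime degree.

\section{Lifts of Frobenius, $p$-adic gluing and nonvanishing of Hurwitz numbers}
\label{main}

\subsection{Branch data and Hurwitz numbers}

For a partition $\mu$ of $n$, let $\ell(\mu)$ be its length,
$\ell^*(\mu)=n-\ell(\mu)$ its colength, and $|\aut(\mu)|=\prod_j m_j(\mu)!$, where
$m_j(\mu)$ is the number of parts equal to $j$.

\begin{definition}
A \emph{datum} of degree $n$ is a sequence $(\mu^{(1)},\dots,\mu^{(k)})$ of
partitions of $n$ with $\sum_i\ell^*(\mu^{(i)})=2n-2$, that is,
\begin{equation}
\sum_{i=1}^k\ell(\mu^{(i)})=(k-2)n+2 .
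\label{RH}
\end{equation}
Its connected Hurwitz number $H_0(\mu^{(1)},\dots,\mu^{(k)})$ is $1/n!$ times the
number of $k$-tuples in $S_n$ that have these cycle types, have product $1$, and
generate a transitive subgroup. The datum is \emph{realizable} if $H_0\neq0$.
\end{definition}

The number $H_0$ is unchanged if the partitions are reordered or the trivial
partition $(1^n)$ is inserted, so we may assume $k\ge3$. Fix distinct points
$b_1,\dots,b_k$ of $\Pb^1$ over an algebraically closed field of characteristic
zero. Consider rational functions with profile $\mu^{(i)}$ over $b_i$, the points of
each such fibre being labelled by the parts. By Riemann's existence theorem, there
are $H_0\prod_i|\aut(\mu^{(i)})|$ of them up to M\"obius transformations of the
source.

For a prime $p$, let $\Fb$ be an algebraic closure of $\Fb_p$ and $W$ its ring of
Witt vectors. The letter $L$ denotes a finite extension of $W[1/p]$, enlarged
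whenever necessary. Three standard results will be used.

\begin{description}
\item[Good reduction] \cite{SGA,Be}. A connected branched covering of $\Pb^1_L$ of
degree less than $p$, whose branch points have distinct reductions, extends to a
finite map of smooth models. Its reduction is a tame covering with the same
profiles.

\item[Plumbing] \cite{FvdP,HS}. Let $Y_1,Y_2$ be smooth projective connected curves
over $L$ with good reduction. Let $t_i$ be a coordinate identifying a residue disc
of $Y_i$ with the open unit disc, and let $0<|\varpi|<1$. Remove the discs
$|t_i|\le|\varpi|$ and identify the annuli $|\varpi|<|t_i|<1$ by $t_1t_2=\varpi$.
The result is a smooth proper connected rigid curve. It is therefore algebraic, and
its meromorphic functions are rational.

\item[Vinogradov's theorem] (in this form, a special case of \cite{GT}). Let
$I_1,I_2,I_3\subset(0,1)$ be open intervals with $1\in I_1+I_2+I_3$. Every
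sufficiently large odd $n$ is a sum of three primes $p_j\in nI_j$.
\end{description}

\subsection{The equations for a lift of $x^p$}
\label{equations}

Fix a prime $p$ and partitions $\lambda^{(2)},\dots,\lambda^{(k)}$ of $p$. Let
$\lambda^{(1)}$ be a sequence of nonzero integers with sum $p$; negative entries are
allowed. Suppose that the lengths $\ell_i$ of the $\lambda^{(i)}$ satisfy
\begin{equation}
\sum_{i=1}^k\ell_i=(k-2)p+2,
\qquad\text{equivalently}\qquad
\sum_{i=3}^k(p-\ell_i)=\ell_1+\ell_2-2 .
\label{RHp}
\end{equation}
Consider the coefficient
\begin{equation}
[x^{\ell_1-1}]\ \prod_{i=3}^k(x-\beta_i)^{p-\ell_i}.
\label{hasse}
\end{equation}
It is a homogeneous polynomial in the $\beta_i$. It is nonzero modulo $p$, because
$\ell_1-1$ is at most the degree of the product and the binomial coefficients
involved are prime to $p$. We can therefore choose units
$\beta_3=1,\beta_4,\dots,\beta_k$ of $W$, distinct modulo $p$, for which
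(\ref{hasse}) is a unit. The branch points will be
\begin{equation}
b_1=0,\qquad b_2=\infty,\qquad b_i=\beta_i^p\quad(i\ge3).
\label{branch}
\end{equation}

Introduce unknowns $\gamma$, $\kappa$ and $y_{i,u}$, for $1\le u\le\ell_i$, with the
normalization
\begin{equation}
y_{1,1}=y_{2,1}=0,\qquad y_{3,1}=1 .
\label{normalization}
\end{equation}
Let $(S,\mm)$ be the ring of formal power series over $W$ in $\gamma-1$, $\kappa$,
and the remaining $y_{1,u}$, $y_{2,u}$ and $y_{i,u}-\beta_i$ ($i\ge3$). The number
of variables is $N=\sum_i\ell_i-1$. Put
\begin{equation}
A_i=\prod_u(x-y_{i,u})^{\lambda^{(i)}_u}\quad(i\ne2),\qquad
A_2=\prod_u(1-y_{2,u}x)^{\lambda^{(2)}_u},\qquad
f=\gamma\,\frac{A_1}{A_2}.
\label{f}
\end{equation}
Then $f\equiv x^p$ modulo $\mm$. Let $D_i$ be the product defining $A_i$ with all
exponents replaced by $1$, and let $B_i=A_i/D_i$ for $i\ge3$. We wish to solve
\begin{equation}
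f\equiv b_i \pmod{A_i},\qquad i=3,\dots,k .
\label{fibres}
\end{equation}
These congruences make sense because $D_1D_2$ is invertible modulo $A_i$.

It is convenient to replace (\ref{fibres}) by another system. By (\ref{RHp}) and
(\ref{normalization}), the two functions
\begin{equation}
\omega=\frac{f'}{f},\qquad \eta=\frac{B_3\cdots B_k}{D_1D_2}
\end{equation}
have the form $\xi=Q/(D_1D_2)$ with $\deg Q\le\ell_1+\ell_2-2$. Expand $1/D_1$ in
powers of $x^{-1}$ and $1/D_2$ in powers of $x$. The product converges
$\mm$-adically, and we write $\langle\xi\rangle_m$ for the coefficient of $x^{-m-1}$
in $\xi$. Modulo $\mm$, this is the coefficient of $x^{\ell_1-1-m}$ in $Q$. Hence
\begin{equation}
Q\longmapsto\bigl(\langle\xi\rangle_m\bigr)_{-\ell_2<m<\ell_1}
\label{moments}
\end{equation}
is an isomorphism of free $S$-modules, and both $\langle\eta\rangle_0$ and
$\langle\eta\rangle_{\ell_1-1}$ are units. Moreover,
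\begin{equation}
\langle\omega\rangle_m=\sum_u\lambda^{(1)}_uy_{1,u}^m\quad(m\ge0),\qquad
\langle\omega\rangle_{-m}=\sum_u\lambda^{(2)}_uy_{2,u}^m\quad(m\ge1).
\label{powersums}
\end{equation}
In particular $\langle\omega\rangle_0=p$. For $i\ge3$, let
$\rho_i=\sum_{m<p}\rho_{i,m}(x-\beta_i)^m$ be the remainder of $f-b_i$ modulo $A_i$.
The new system consists of the $N$ equations
\begin{align}
\langle\omega\rangle_m&=\kappa\,\langle\eta\rangle_m,
 &&-\ell_2<m<\ell_1, \label{E1}\\
\rho_{i,m}&=0,
 &&i\ge3,\quad m=0\ \text{ or }\ p-\ell_i<m<p. \label{E2}
\end{align}

\begin{lemma}
\label{implies}
In any $S$-algebra, equations (\ref{E1}) and (\ref{E2}) imply (\ref{fibres}).
\end{lemma}

\begin{proof}
Since (\ref{moments}) is an isomorphism, (\ref{E1}) gives $\omega=\kappa\eta$. Thus
$f'\equiv0$ modulo $B_i$. As $B_i$ divides $A_i$ and $A_i'$, it follows that
$\rho_i'\equiv0$ modulo $B_i$. By (\ref{E2}), $\rho_i$ lies in the span of the
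$(x-\beta_i)^m$ with $1\le m\le p-\ell_i$. On this span, the map
$\rho\mapsto\rho'\bmod B_i$ has a square matrix over $S$. Modulo $\mm$ the matrix is
diagonal, with entries $1,\dots,p-\ell_i$, so it is invertible. Hence $\rho_i=0$.
\end{proof}

\subsection{Hurwitz numbers of prime degree}

\begin{lemma}
\label{cluster}
Let $\lambda$ be a partition of $p$ of length $\ell$, let $y_1,\dots,y_\ell$ be
elements of an $\Fb$-algebra, and let $A=\prod_u(x-y_u)^{\lambda_u}$. Then
$A=x^p-y_1^p$ if and only if
\begin{equation}
\sum_u\lambda_u(y_u-y_1)^m=0,\qquad 1\le m<\ell .
\label{clustereq}
\end{equation}
These equations in the $\ell-1$ differences $y_u-y_1$ define a local $\Fb$-algebra
of dimension $(\ell-1)!$.
\end{lemma}

\begin{proof}
We may assume $y_1=0$. Then $A=x^p$ if and only if $A'=0$. The fraction
$A'/A=\sum_{m\ge0}x^{-m-1}\sum_u\lambda_uy_u^m$ has a monic denominator of degree
$\ell$. It therefore vanishes if and only if its first $\ell$ coefficients do, and
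the first of these is $p=0$. Over a field, $A=x^p$ forces all the $y_u$ to vanish.
The dimension now follows from B\'ezout's theorem for homogeneous equations of
degrees $1,\dots,\ell-1$.
\end{proof}

\begin{theorem}
\label{prime}
Every datum of prime degree $p$ satisfies
\begin{equation}
H_0(\mu^{(1)},\dots,\mu^{(k)})\ \ge\
p^{k-3}\prod_{i=1}^k\frac{(\ell(\mu^{(i)})-1)!}{|\aut(\mu^{(i)})|}.
\label{bound}
\end{equation}
\end{theorem}

\begin{proof}
Take $\lambda^{(i)}=\mu^{(i)}$, and let $R$ be the quotient of $S$ by (\ref{E1}) and
(\ref{E2}). We first compute $R/pR$. Equation (\ref{E1}) with $m=0$ gives
$\kappa=0$. By (\ref{powersums}) and Lemma \ref{cluster}, the other equations
(\ref{E1}) then say exactly that $A_1=x^p$ and $A_2=1$. By Lemma \ref{implies},
(\ref{E2}) becomes equivalent to $A_i=x^p-b_i/\gamma$ for $i\ge3$. Since
$y_{3,1}=b_3=1$, this forces $\gamma=1$. Thus $R/pR$ is defined by the equations
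(\ref{clustereq}) for each of the $k$ partitions, together with
$(y_{i,1}-\beta_i)^p=0$ for $i\ge4$. Its dimension over $\Fb$ is
\begin{equation}
r=p^{k-3}\prod_{i=1}^k(\ell_i-1)! .
\end{equation}
The $N$ equations and $p$ therefore form a system of parameters in the regular local
ring $S$, and hence a regular sequence. It follows that $R$ is a free $W$-module of
rank $r$.

A point of $R$ with values in $L$ gives a rational function $f$. It has degree $p$,
since $A_1$ and $A_2$ have coprime reductions. Its fibre over $b_i$ is the divisor
of $A_i$, regarded as a binary form of degree $p$, and so has at most $\ell_i$
points. The total ramification of $f$ is $2p-2=\sum_i(p-\ell_i)$. Consequently the
$y_{i,u}$ are distinct for each $i$, the profiles are the $\mu^{(i)}$, and there are
no other critical points.

It remains to see that $R[1/p]$ is reduced. Let a dot denote a first order
deformation of a point. Near a labelled point $y$ of index $e$, a local parameter at
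the branch point pulls back to a unit times $(t-y)^e$, where $t$ is $x$ or $1/x$.
Hence the vector field $(\dot f/f')\,\partial_x$ is regular there, with value
$-\dot y\,\partial_t$. It is also regular away from the critical points. By
(\ref{normalization}) it vanishes at $0,1,\infty$, so it is zero. Thus all
$\dot y_{i,u}$ vanish, and so do $\dot\gamma$ and $\dot\kappa$.

We obtain $r$ distinct labelled rational functions. By (\ref{normalization}), no two
of them differ by a M\"obius transformation.
\end{proof}

\subsection{The gluing theorem}

We next take $\lambda^{(1)}$ to have one negative entry. This requires a logarithmic
differential in characteristic $p$ with prescribed residues and a single zero.

\begin{definition}
\label{admissible}
Let $0<\alpha<p$, and let $\nu$ be a partition of $p+\alpha$. The pair
$(\nu,\alpha)$ is \emph{admissible} if one of the following holds.
\begin{enumerate}
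\item[(i)] Some part $X$ of $\nu$ satisfies $\alpha<X<p$, and the other parts are
not all equal.
\item[(ii)] No collection of parts of $\nu$ has sum $\alpha$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{tail}
Let $(\nu,\alpha)$ be admissible, and write
$(r_1,\dots,r_M)=(\nu_1,\dots,\nu_{\ell(\nu)},-\alpha)$. Then $M\le p$, no $r_u$ is
divisible by $p$, and there are distinct $\zeta_1=0,\zeta_2=1,\dots,\zeta_M\in\Fb$
with
\begin{equation}
\sum_u r_u\zeta_u^m=0\quad(0\le m\le M-2),\qquad \sum_u r_u\zeta_u^{M-1}\ne0 .
\label{taileq}
\end{equation}
\end{lemma}

\begin{proof}
The equalities in (\ref{taileq}) are invariant under affine transformations. The
inequality follows from the other assertions by the Vandermonde determinant.

(i) The $M-2$ parts other than $X$ have sum $d=p+\alpha-X$, and $\alpha<d<p$. They
can be ordered so that no partial sum equals $\alpha$. Indeed, suppose that an
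initial segment has sum $\alpha$. Some part inside it differs from some part outside
it. Move these two parts next to the dividing point and interchange them.

Cut $\{1,\dots,d\}$ into consecutive intervals with these lengths. Let $\sigma$ be
the product of the increasing cycles on the intervals, and let $E$ be the set of
their right ends. Put $C=(1\,\cdots\,d)$ and
$\sigma'=(1\,\cdots\,\alpha)(\alpha+1\,\cdots\,d)$. Then $C^{-1}\sigma$ is a cycle
with support $E$, and $C^{-1}\sigma'=(\alpha\ d)$. Since $d\in E$ and
$\alpha\notin E$, the product $\sigma'^{-1}\sigma$ is a single cycle of length
$M-1$. It meets every interval, so $\sigma$ and $\sigma'$ generate a transitive
group. In particular $M-1\le d<p$.

These three permutations have $d+2$ cycles in all. They therefore define a rational
function $G$ of degree $d$. Its zeros have as orders the parts other than $X$, and
its poles have orders $\alpha$ and $p-X$. It has a point of index $M-1$ over $1$,
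which we place at infinity. By good reduction, such a function also exists over
$\Fb$:
\begin{equation}
G(z)=\prod_u(z-\zeta_u)^{r'_u}=1+O(z^{1-M}).
\end{equation}
Here the $\zeta_u$ are distinct, and $r'$ is $r$ with $X$ replaced by $X-p$.
Expanding $G'/G$ at infinity gives the equalities in (\ref{taileq}). Finally,
$0<|r_u|<p$ for all $u$.

(ii) Since $p+\alpha<2p$, the hypothesis says that no nonempty proper subsum of the
$r_u$ is divisible by $p$. The partial sums of $r$ are then distinct modulo $p$, so
$M\le p$. With $\zeta_1=0$, the equations for $1\le m\le M-2$ are $M-2$ homogeneous
equations in $M-1$ unknowns, and have a nonzero solution. Suppose that its
coordinates take $j$ distinct values, with $2\le j\le M-1$. By the Vandermonde
determinant, the sum of the $r_u$ over each level set is zero in $\Fb$. This is
excluded, so $j=M$.
\end{proof}

\begin{theorem}
\label{gluing}
Let $p$ be a prime, and let
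\begin{equation}
\DD'=\bigl(\tau^{(1)}\cup(\alpha),\ \tau^{(2)},\ \dots,\ \tau^{(k)}\bigr)
\end{equation}
be a realizable datum of degree $s<p$. Let $\nu$ be a partition of $p+\alpha$, and
$\lambda^{(2)},\dots,\lambda^{(k)}$ partitions of $p$, such that
\begin{equation}
\DD=\bigl(\tau^{(1)}\cup\nu,\ \tau^{(2)}\cup\lambda^{(2)},\ \dots,\
\tau^{(k)}\cup\lambda^{(k)}\bigr)
\end{equation}
is a datum of degree $s+p$. If $(\nu,\alpha)$ is admissible, then $\DD$ is
realizable.
\end{theorem}

\begin{proof}
Take $\lambda^{(1)}=(r_1,\dots,r_M)$ and $\zeta_u$ as in Lemma \ref{tail}.
Subtracting (\ref{RH}) for $\DD'$ from (\ref{RH}) for $\DD$ gives (\ref{RHp}), with
$\ell_1=M$. We first construct a function $f$ as in Section \ref{equations}, and
then replace a disc around its pole of order $\alpha$ by a realization of $\DD'$.

\medskip\noindent{\em Step 1: lifting.} Substitute
\begin{equation}
y_{1,u}=\pi z_u,\qquad z_1=0,\quad z_2=1,\qquad \kappa=\pi^{M-1}\kappa' .
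\end{equation}
Replace the equations (\ref{E1}) with $m\ge0$ by
\begin{equation}
\sum_u r_uz_u^m=\pi^{M-1-m}\,\kappa'\,\langle\eta\rangle_m,\qquad 0\le m\le M-1,
\label{E3}
\end{equation}
which imply them on multiplication by $\pi^m$. There are still $N$ equations and $N$
unknowns. They have a solution over $\Fb$, namely
\begin{equation}
\pi=0,\qquad z_u=\zeta_u,\qquad y_{2,u}=0,\qquad y_{i,u}=\beta_i\ \ (i\ge3),
\qquad\gamma=1,
\label{basepoint}
\end{equation}
with the nonzero value of $\kappa'$ determined by (\ref{E3}) for $m=M-1$. Let $R'$
be the power series ring over $W$ centred at this solution, divided by the $N$
equations.

Consider an integral domain that is a quotient of $R'/pR'$. In it, (\ref{E3}) with
$m=0$ gives $\pi=0$, since $\kappa'$ and $\langle\eta\rangle_0$ are units. The
equations for $1\le m\le M-2$ become $\sum_ur_uz_u^m=0$. Their Jacobian matrix with
respect to $z_3,\dots,z_M$ at (\ref{basepoint}) is $(m\,r_u\zeta_u^{m-1})$, which is
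invertible by Lemma \ref{tail}. Hence $z_u=\zeta_u$. Now $A_1=x^p$ and $\kappa=0$.
As in the proof of Theorem \ref{prime}, we get $A_2=1$, $\gamma=1$ and
$A_i=(x-\beta_i)^p$. So all the unknowns, including $\kappa'$, take their values at
(\ref{basepoint}).

Thus $R'/pR'$ is Artinian, and $R'$ is a nonzero finite free $W$-module as before.
Choose a point of $R'$ with values in $L$. Equation (\ref{E3}) with $m=0$ shows that
$|\pi|^{M-1}=|p|$. In particular $0<|\pi|<1$, and the $y_{1,u}$ are distinct.

The resulting function $f$ has degree $p+\alpha$. By Lemma \ref{implies} and
(\ref{RHp}), its ramification over the points (\ref{branch}) is at least
\begin{equation}
(p+\alpha-M+1)+(\alpha-1)+\sum_{i=2}^k(p-\ell_i)=2(p+\alpha)-2 .
\end{equation}
Equality must hold. So $f$ has no other branch points, and its profiles are
\begin{equation}
\nu\ \text{ over }0,\qquad \lambda^{(2)}\cup(\alpha)\ \text{ over }\infty,\qquad
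\lambda^{(i)}\cup(1^\alpha)\ \text{ over }b_i\quad(i\ge3).
\label{profiles}
\end{equation}

\medskip\noindent{\em Step 2: plumbing.} Use the coordinate $z=x/\pi$ on the source
of $f$. On the residue disc $|z-z_M|<1$ we have $f=\pi^p(z-z_M)^{-\alpha}U$, where
$U$ is an invertible power series with integral coefficients. As $p\nmid\alpha$,
such a series has an $\alpha$-th root. The disc therefore has a coordinate $t_1$
with
\begin{equation}
f=(\varpi/t_1)^\alpha,\qquad \varpi^\alpha=\pi^p .
\end{equation}
Let $g$ be a realization of $\DD'$ with the branch points (\ref{branch}). It has
good reduction because $s<p$. Hence the residue disc of the zero labelled $\alpha$
has a coordinate $t_2$ with $g=t_2^\alpha$.

Plumb the two sources by $t_1t_2=\varpi$. The functions $f$ and $g$ agree on the
identified annuli, and so define a rational function on a connected curve. The disc
removed from the source of $f$ contains the pole of order $\alpha$, the $\alpha$
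simple points $t_1^\alpha=\pi^p/b_i$ over each $b_i$ with $i\ge3$, and no zero. The
disc removed from the source of $g$ meets the fibres over (\ref{branch}) only in the
zero of order $\alpha$. By (\ref{profiles}), the new covering has exactly the
profiles $\DD$, and it has no other branch points.
\end{proof}

By symmetry, the part $\alpha$ may lie in any one of the $k$ partitions.

\subsection{Hurwitz numbers of arbitrary degree}

\begin{definition}
A partition is \emph{$c$-primitive} if, for every integer $e\ge2$, at least $c$ of
its parts are not divisible by $e$.
\end{definition}

Equivalently, the greatest common divisor of the parts is $1$ after any $c-1$ of
them are deleted. Zieve's hypothesis is the case $c=1$. A partition with $c$ parts
equal to $1$ is $c$-primitive. We can now state the main results.

\begin{theorem}
\label{bounded}
For every $B$ there is a constant $c=c(B)$ with the following property. A datum
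whose parts are all at most $B$ is realizable, provided that all of its partitions,
with at most one exception, are $c$-primitive.
\end{theorem}

\begin{theorem}
\label{mean}
For every $\epsilon>0$ there is a constant $c=c(\epsilon)$ with the following
property. A datum of degree $n$ is realizable, provided that each of its partitions
is $c$-primitive and has at least $\epsilon n$ parts, none larger than $n/c$.
\end{theorem}

The constants depend neither on the degree nor on the number of branch points. The
two theorems are proved together in the rest of this section.

\subsubsection{Regular parts and defects}

Suppose that one of the theorems is false. Then there is a sequence of
non-realizable data satisfying its hypotheses with $c\to\infty$, and hence with
$n\to\infty$. All asymptotic notation refers to this sequence, and we pass to
subsequences freely. It has two properties.
\begin{enumerate}
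\item[(P1)] For a fixed $\epsilon>0$, each partition has at least $\epsilon n$
parts. All parts are $o(n)$, and in the case of Theorem \ref{bounded} they are
$O(1)$.
\item[(P2)] Each partition is $c$-primitive with $c\to\infty$. In the case of
Theorem \ref{bounded}, one exception is allowed.
\end{enumerate}

Suppose that two permutations of types $\mu,\mu'$ have a product of type $\mu''$,
with $\ell^*(\mu'')=\ell^*(\mu)+\ell^*(\mu')$. Replacing $\mu,\mu'$ by $\mu''$ in a
non-realizable datum gives a non-realizable datum, since any permutation of type
$\mu''$ factors in the same way. We apply this twice.

First, if two partitions each move at most $n/3$ points, multiply permutations with
disjoint supports. The new partition has at least $n/3$ parts equal to $1$, so (P1)
and (P2) persist. Repeat until at most one such partition is left. The numbers of
moved points add up to less than $4n$, so now $k\le12$. We may assume that $k$ is
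constant; by (P1) and (\ref{RH}), $k\ge3$. By (P1), each $\mu^{(i)}$ has at least
$\epsilon n/2$ parts of size at most $2/\epsilon$. So there are constants $a_i$ and
$\delta>0$ such that $\mu^{(i)}$ has at least $\delta n$ parts equal to $a_i$.

Second, suppose that the one remaining partition of small support moves only $o(n)$
points. Absorb it into another partition $\mu^{(i)}$, letting each nontrivial cycle
of length $x$ join $x$ distinct parts $a_i$ into a single part $xa_i$. This uses
$o(n)$ of the parts $a_i$. It preserves all the properties above, after decreasing
$\epsilon$ and $\delta$. We may thus assume that each partition moves at least
$\delta n$ points.

Call the parts of $\mu^{(i)}$ equal to $a_i$ \emph{regular}, and the others
\emph{defects}. Define the \emph{curvature} of a defect $x$ of $\mu^{(i)}$, and two
global quantities, by
\begin{equation}
K(x)=1-\frac{x}{a_i},\qquad \Delta=\sum_{\text{defects}}|K(x)|,\qquad
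\chi=\sum_{i=1}^k\frac1{a_i}-k+2 .
\end{equation}
Then $|K(x)|\ge1/a_i$, $x=O(|K(x)|)$ and $\Delta=O(n)$. Relation (\ref{RH}) reads
\begin{equation}
\chi n+\sum_{\text{defects}}K(x)=2 .
\label{GB}
\end{equation}
In each partition other than the exception in (P2), the number of defects tends to
infinity. This follows from (P2) if $a_i\ge2$, and from (P1) and the lower bound on
the number of moved points if $a_i=1$. In particular $\Delta\to\infty$.

We may assume that the number of defects of $\mu^{(i)}$ in each residue class modulo
$a_i$ either is bounded or tends to infinity. The classes of the second kind
generate a subgroup $e_i\Zb/a_i\Zb$, where $e_i$ divides $a_i$. All but boundedly
many parts of $\mu^{(i)}$ are divisible by $e_i$. By (P2), after reordering we have
$e_i=1$ for $i<k$. Put $e=e_k$. If $e>1$, all parts are bounded.

\subsubsection{Splitting a datum along a sum of primes}

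For large $n$ we can write
\begin{equation}
n=p_0+\dots+p_h,\qquad s_j:=p_j+\dots+p_h,\qquad s_{j}<p_{j-1}\quad(1\le j\le h),
\end{equation}
where the $p_j$ are primes and each $p_j/n$ is bounded away from zero. For odd $n$,
take $h=2$ and apply Vinogradov's theorem with proportions near $(0.7,0.2,0.1)$. For
even $n$, take $h=3$, choose a prime $p_0\sim0.6n$, and decompose $n-p_0$ in the
same way.

An index $i_0$ will be chosen below. Call $j\in\{1,\dots,h\}$ \emph{ordinary} if $e$
divides $n-s_j$, and \emph{special} otherwise. Put $i(j)=i_0$ if $j$ is ordinary and
$i(j)=k$ if it is special. Given a distribution of the defects into disjoint sets
$T_0,\dots,T_h$, define
\begin{equation}
\alpha_j=a_{i(j)}\Bigl(\chi s_j-1+\sum_{x\in T_j\cup\dots\cup T_h}K(x)\Bigr),
\qquad 1\le j\le h .
\label{alpha}
\end{equation}
We try to form a datum $\DD_j$ of degree $s_j$. Its $i$-th partition consists of the
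defects of $\mu^{(i)}$ in $T_j\cup\dots\cup T_h$, an extra part $\alpha_j$ if
$i=i(j)$, and as many parts $a_i$ as are needed to reach the sum $s_j$. The numbers
of parts $a_i$ are a priori rational. Definition (\ref{alpha}) says precisely that
the total number of parts is $(k-2)s_j+2$. Consider the following condition.
\begin{enumerate}
\item[(a)] For $i\ne i(j)$, the defects of $\mu^{(i)}$ in
$T_0\cup\dots\cup T_{j-1}$ have sum congruent to $n-s_j$ modulo $a_i$.
\end{enumerate}
It makes the number of parts $a_i$ an integer for each $i\ne i(j)$. Since the total
is an integer, the same is then true for $i=i(j)$, and so $\alpha_j$ is an integer.

\begin{lemma}
\label{distribution}
Along a subsequence, $i_0$ and $T_0,\dots,T_h$ can be chosen so that {\rm(a)} holds
for $1\le j\le h$, together with the following conditions.
\begin{enumerate}
\item[\rm(b)] For a fixed $\delta'>0$ and all $i$ and $0\le j\le h$, the defects of
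$\mu^{(i)}$ in $T_j$ have sum at most $p_j-\delta'n$.
\item[\rm(c)] Each $\alpha_j$ is positive and is $o(n)$.
\item[\rm(d)] If $j$ is ordinary, $T_{j-1}$ contains at least two defects of
$\mu^{(i_0)}$. Moreover $\alpha_j$ is smaller than $a_{i_0}$, or than one of these
defects, or than $\alpha_{j-1}$ with $j-1$ ordinary.
\item[\rm(e)] The parts of $\mu^{(k)}$ not divisible by $e$ lie in $T_h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Place the parts mentioned in (e) in $T_h$; their total size is bounded. Moving a
defect between $T_{j-1}$ and $T_j$ affects $\alpha_j$ and condition (a) for this $j$
only.

For each $j\ge1$, each $i$, and each residue class modulo $a_i$ that contains
unboundedly many defects of $\mu^{(i)}$, place $a_i$ of these defects in $T_j$. Call
them \emph{reserves}. Choosing those with the smallest $|K|$, we ensure that they
have total size $o(\Delta)$. By moving reserves from $T_j$ to $T_{j-1}$, the sum in
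(a) can be changed by any element of $e_i\Zb/a_i\Zb$. This suffices to achieve (a).
Indeed, if $e_i>1$ and $i\neq i(j)$, then $i=k$ and $j$ is ordinary, so both sides
of the congruence are multiples of $e$. We now distinguish two cases.

\medskip\noindent{\em Case I: $\max|K(x)|=o(\Delta)$.} Choose $i_0$ and a sign such
that the defects of $\mu^{(i_0)}$ whose curvature has this sign contribute at least
$\Delta/2k$ to $\Delta$. Take the $2h$ largest defects of $\mu^{(i_0)}$ not yet
placed, and put two in each of $T_0,\dots,T_{h-1}$. Call the remaining unplaced
defects of $\mu^{(i_0)}$ with the chosen sign \emph{movable}. Let $X_0$ be the
maximum of $a_{i_0}$ and the movable defects. Then (d) holds whenever
$\alpha_j<X_0$.

Put each unplaced defect, independently, in $T_j$ with probability $p_j/n$. For any
collection of defects, the size and the curvature received by $T_j$ have variance
\begin{equation}
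O\Bigl(\sum K(x)^2\Bigr)=O\bigl(\Delta\max|K(x)|\bigr)=o(\Delta^2).
\end{equation}
By Chebyshev's inequality, there is an outcome in which each $T_j$ receives the
fraction $p_j/n$, up to an error $o(\Delta)$, of each of the following: the total
curvature, the curvature of the movable defects, and the total size of the defects
of each $\mu^{(i)}$. Since the regular parts of $\mu^{(i)}$ have sum at least
$\delta n$, condition (b) holds. By (\ref{GB}), $\alpha_j=o(\Delta)$.

Each of the sets now holds movable defects whose total $|K|$ is at least a fixed
multiple of $\Delta$. Moving one of them, $x$, between $T_{j-1}$ and $T_j$ changes
$\alpha_j$ by $\pm a_{i(j)}K(x)$, with the sign determined by the direction. We can
therefore raise or lower $\alpha_j$, one step at a time, through any distance
$o(\Delta)$. The defects moved have total size $o(\Delta)$.

Treat $j=1,\dots,h$ in turn. If $j$ is ordinary, first use the reserves to achieve
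(a), so that $\alpha_j$ is an integer. The steps then preserve (a), and have
absolute value $|a_{i_0}-x|\le X_0-1$. They cannot jump over
$\{1,\dots,X_0-1\}$, so we can bring $\alpha_j$ into this set. If $j$ is special,
all parts are bounded, and the reserves can change $\alpha_j$ by at most a constant.
First raise $\alpha_j$ above that constant, and then achieve (a). Conditions
(a)--(e) now hold.

\medskip\noindent{\em Case II: some defect $X$ has $|K(X)|\ge\theta\Delta$, for a
fixed $\theta>0$.} Let $\mu^{(i_0)}$ be the partition containing $X$. For large $n$
we have $X\ge\theta\Delta\to\infty$. Hence we are in the setting of Theorem
\ref{mean}, so $e=1$ and every $j$ is ordinary. Since $X=o(n)$, also $\Delta=o(n)$.
Thus (b) holds for every distribution, and (\ref{GB}) forces $\chi=0$. It then
follows from (\ref{GB}) that the positive curvatures add up to more than $\Delta/2$.
Each is less than $1$, so there are more than $\Delta/2$ of them.

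Fix a small $\theta'>0$. In each of $T_1,\dots,T_h$, place
$\lfloor\theta'\Delta\rfloor$ defects of positive curvature and two defects of
$\mu^{(i_0)}$ of size $o(\Delta)$. Place $X$, a second defect of $\mu^{(i_0)}$, and
all remaining defects in $T_0$. This is possible because $\mu^{(i_0)}$ has
unboundedly many defects. Now use the reserves to achieve (a). For $j\ge1$, the
curvature of $T_j$ is at least a fixed positive multiple of $\Delta$, and at most
$\theta'\Delta+o(\Delta)$. If $h\,a_{i_0}\theta'<\theta$, then (\ref{alpha}) gives
\begin{equation}
X>\alpha_1>\dots>\alpha_h>0
\end{equation}
for large $n$. This proves (c) and (d).
\end{proof}

\begin{proof}[Proof of Theorems \ref{bounded} and \ref{mean}]
Take $n$ large, and choose the distribution of Lemma \ref{distribution}. Let $\DD_0$
be the original datum. By (a), (b) and (c), each $\DD_j$ is a datum of degree $s_j$.
For $j\ge1$, the datum $\DD_{j-1}$ arises from $\DD_j$ by deleting $\alpha_j$ and
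adding the defects in $T_{j-1}$, the part $\alpha_{j-1}$ if $j\ge2$, and regular
parts. By (b) and (c), the number of regular parts added to each partition tends to
infinity. The added parts form a partition $\nu$ of $p_{j-1}+\alpha_j$ in position
$i(j)$, and partitions of $p_{j-1}$ in the other positions. We check that
$(\nu,\alpha_j)$ is admissible for the prime $p_{j-1}$.

Suppose that $j$ is ordinary. By (d), $\nu$ has a part larger than $\alpha_j$. This
part is $o(n)$, hence smaller than $p_{j-1}$. The other parts include a defect and a
regular part, so they are not all equal. Thus Definition \ref{admissible}(i)
applies.

Suppose that $j$ is special. Summing the $k$-th partition of $\DD_j$ and using (e),
we find $\alpha_j\equiv s_j-n\not\equiv0$ modulo $e$. All parts of $\nu$, except
possibly $\alpha_{j-1}$, are multiples of $e$. Every subsum of $\nu$ is therefore
congruent modulo $e$ to $0$ or to $p_{j-1}+\alpha_j$. Neither is congruent to
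$\alpha_j$, since the prime $p_{j-1}$ exceeds $e$. Thus Definition
\ref{admissible}(ii) applies.

The datum $\DD_h$ has prime degree, so it is realizable by Theorem \ref{prime}.
Since $s_j<p_{j-1}$, Theorem \ref{gluing} shows successively that
$\DD_{h-1},\dots,\DD_0$ are realizable. This contradicts the choice of the sequence.
\end{proof}

\section{Special cases, limitations and examples}
\label{examples}

\subsection{Polynomials ($\mu^{(k)}=(p)$)}

When one profile is a full cycle, the coverings are polynomials. Goulden and Jackson
\cite{GJ} showed that their Hurwitz number, in any degree $n$, is
\begin{equation}
n^{k-3}\prod_{i=1}^k\frac{(\ell(\mu^{(i)})-1)!}{|\aut(\mu^{(i)})|}.
\end{equation}
So (\ref{bound}) is an equality in this case. Theorem \ref{prime} says that, in
prime degree, the same expression remains a lower bound when no profile is a full
cycle.

\subsection{Weighted Hurwitz numbers ($G(z)=\prod_i(1+w_iz)$, $n=p$)}

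Let $w_i\ge0$ with $\sum_iw_i<\infty$. This includes the elementary quantum
weighting of \cite{H}, for which the $w_i$ are the products $q^jc_l$, when
$0\le q<1$ and the $c_l$ are nonnegative and summable. The connected genus zero
weighted Hurwitz number is
\begin{equation}
H_{0,G}(\mu,\nu)=\sum_{\mu^{(1)},\mu^{(2)},\dots}
H_0(\mu,\nu,\mu^{(1)},\mu^{(2)},\dots)\prod_iw_i^{\ell^*(\mu^{(i)})},
\end{equation}
where the colengths of the $\mu^{(i)}$ add up to $d=\ell(\mu)+\ell(\nu)-2$. The sum
of $p\,(\ell-1)!/|\aut(\lambda)|$ over the partitions $\lambda$ of $p$ of length
$\ell\ge1$ is $\binom p\ell$. Summing (\ref{bound}) therefore gives, for partitions
$\mu,\nu$ of a prime $p$,
\begin{equation}
H_{0,G}(\mu,\nu)\ \ge\
\frac{(\ell(\mu)-1)!\,(\ell(\nu)-1)!}{p\,|\aut(\mu)|\,|\aut(\nu)|}\;
[z^d]\prod_i\bigl((1+w_iz)^p-(w_iz)^p\bigr),
\end{equation}
with equality if $\nu=(p)$.

\subsection{Planar maps ($k=3$, $\mu^{(3)}=(2^E)$)}

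A realization of $(\mu,\nu,(2^E))$ is a connected planar map with $E$ edges, vertex
degrees $\mu$ and face degrees $\nu$. Loops and multiple edges are allowed. Relation
(\ref{RH}) is Euler's formula $\ell(\mu)-E+\ell(\nu)=2$. By Theorem \ref{bounded},
Euler's formula is the only constraint on two partitions of $2E$ that have parts at
most $B$, where $B\ge2$, and are $c(B)$-primitive. In theorems of Eberhard type
\cite[Sec.~13.3]{Gr}, which concern polyhedra, the number of faces of one size is
left free. Here every multiplicity is prescribed.

\subsection{Subgroups of the modular group}

A genus zero subgroup of index $n$ in $PSL_2(\Zb)$ corresponds to a realization of
\begin{equation}
\bigl((2^{(n-\epsilon_2)/2},1^{\epsilon_2}),\
(3^{(n-\epsilon_3)/3},1^{\epsilon_3}),\ \nu\bigr).
\end{equation}
Here $\epsilon_2$ and $\epsilon_3$ are the numbers of elliptic points of orders $2$
and $3$, and $\nu$ lists the cusp widths. Let $B\ge3$. If
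$\epsilon_2,\epsilon_3\ge c(B)$, Theorem \ref{bounded} shows that every list of cusp
widths at most $B$ allowed by the genus formula occurs.

\subsection{Degree $p+1$ ($s=\alpha=1$)}

Theorem \ref{gluing} involves no unspecified constants. For instance, take $\DD'$ of
degree $1$. The pair $(\nu,1)$ is admissible if $\nu$ has no part equal to $1$, or
has at least two parts greater than $1$. Hence a datum of degree $p+1$ is realizable
whenever one partition is of this kind and all the others have a part equal to $1$.
In particular, let $2E-1$ be prime. Then any two partitions of $2E$ that satisfy
Euler's formula and both contain a part $1$ are the vertex and face degrees of a
planar map.

\subsection{Euclidean data ($c=1$) and the remaining cases}

The datum
\begin{equation}
\bigl((2^{2m},1),\ (4^m,1),\ (4^m,1)\bigr),\qquad n=4m+1,
\end{equation}
is realizable if and only if $n$ is a sum of two squares \cite{PP}. Its three
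partitions are $1$-primitive. So $c=1$ does not suffice in Theorems \ref{bounded}
and \ref{mean}, and (\ref{bound}) fails in composite degree, for example at $n=21$.
For prime $n$, Theorem \ref{prime} applied to this datum recovers Fermat's two
squares theorem.

Together, the two main theorems locate the possible exceptions in genus zero. Any
sequence of non-realizable data with $n\to\infty$ has a subsequence of one of three
kinds: some partition has $o(n)$ parts; some part is at least a fixed fraction of
$n$; or some partition has all but boundedly many parts divisible by a fixed
$e\ge2$. If the parts are bounded, at least two partitions have this last property.
Deciding which data of these three kinds are realizable remains open.

\end{document}
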